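\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\newcommand{\na}{\mathbb{N}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bra}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\begin{document}

\title[Optimal rate of dispersion for periodic potentials]
{Exponentially Flat Bands and the Optimal Rate of Dispersion on Modulation
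Spaces for Schr\"odinger Evolution Operators with Periodic Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which rates of decay are shared by all Schwartz solutions of
Schr\"odinger equations with smooth periodic potentials. For every lattice in
dimension $n\ge4$, and for cubic lattices in dimension three, these solutions
decay faster than any negative power of $\log t$, and no better rate holds.
The obstruction comes from Bloch bands which are exponentially flat on balls
of polynomial size.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behaviour for large times of the solution to
\begin{align}\label{SE}
\begin{cases}
i\partial_t u(t,x)=-\frac12\Delta u(t,x)+V(x)u(t,x), &(t,x)\in\re\times\re^n,\\
u(0,x)=u_0(x), &x\in\re^n,
\end{cases}
\end{align}
measured in the modulation spaces $M^{p,q}$. We fix a lattice
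$\Gamma\subset\re^n$ of full rank and take $V$ in the Fr\'echet space
$C^\infty_\Gamma$ of real valued smooth $\Gamma$-periodic functions. Our lower
bounds are proved under the assumption
\begin{align}\label{assumption}
n\ge4\ \text{ and $\Gamma$ is arbitrary,}\qquad\text{or}\qquad
n=3\ \text{ and $\Gamma$ is cubic.}
\end{align}
Here \emph{cubic} means that $\Gamma$ contains three nonzero orthogonal vectors
of equal length. The simple, face-centered and body-centered cubic lattices are
examples.

The global theory of nonlinear equations in modulation spaces rests on the
following estimate.

\begin{theoremA}
(Wang-Hudzik \cite{WH})
If $V=0$, $2\le p\le\infty$, $1/p+1/p'=1$ and $1\le q\le\infty$, then
$$\|u(t,\cdot)\|_{M^{p,q}}\le C(1+|t|)^{-n(1/2-1/p)}\|u_0\|_{M^{p',q}},
\quad t\in\re .$$
\end{theoremA}

For potentials which do not decay at infinity, there are estimates on bounded
time intervals.

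\begin{theoremB}
(Kato-Kobayashi-Ito \cite{KKI})
Let $V$ be smooth and real valued, not necessarily periodic, with bounded
derivatives of every order $\ge1$. For $1\le p,q\le\infty$ and $T>0$,
$$\|u(t,\cdot)\|_{M^{p,q}}\le C_T\|u_0\|_{M^{p,q}},\quad |t|\le T.$$
When $p=q$, bounded derivatives of every order $\ge2$ suffice.
\end{theoremB}

One would like to know what remains of Theorem A for the potentials of
Theorem B. Some of them have bound states, so a restriction is needed. Periodic
potentials are the first class to consider, since the spectrum is absolutely
continuous (Thomas \cite{Thomas}) and the motion is ballistic (Asch-Knauf
\cite{AK}). In one dimension the answer is a power law.

\begin{theoremC}
(Firsova \cite{Firsova}, Cuccagna \cite{Cuccagna})
If $n=1$ and $V\in C^\infty_\Gamma$, then
$$\|u(t,\cdot)\|_{L^\infty}\le C|t|^{-1/3}\|u_0\|_{L^1},\quad |t|\ge1 .$$
\end{theoremC}

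See Cuccagna-Visciglia \cite{CV} for nonlinear scattering and
Damanik-Fillman-Young \cite{DFY} for discrete operators. Theorem C gives the
rate $|t|^{-n/3}$ for sums of one dimensional potentials in orthogonal
variables. For general periodic potentials in dimension $n\ge2$ we know of no
published rate of decay (see the discussion in Komech-Kopylova \cite{KK}).

Our main result is that no power law holds, and that in fact nothing better than
a power of $\log t$ can be asserted.

\begin{theorem}\label{slow}
Assume \eqref{assumption}. Let $w$ be a positive function on $[2,\infty)$ with
$$\liminf_{T\to\infty}\,w(T)(\log T)^A=0\quad\text{for every }A>0 .$$
Then for all $V$ in a dense $G_\delta$ subset of $C^\infty_\Gamma$ there is a
residual set of $u_0\in\cS(\re^n)$ for which the solution of \eqref{SE} satisfies
$$\limsup_{T\to\infty}\ \frac1{w(T)}\cdot\frac1T\int_0^T
\|u(t,\cdot)\|_{M^{\infty,\infty}}\,dt=\infty .$$
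\end{theorem}

Every $L^p$ and every $M^{p,q}$ embeds in $M^{\infty,\infty}$. Taking
$w(T)=e^{-\sqrt{\log T}}$, we obtain arbitrarily small smooth periodic potentials
for which every dispersive estimate with a power rate fails, as does every global
Strichartz estimate with a finite time exponent. No weight and no loss of
derivatives restores them.

The cause lies in the Bloch operators $H_V(k)=\frac12(-i\nabla+k)^2+V$ on
$\re^n/\Gamma$. By Thomas's theorem they have no eigenvalue which is independent
of $k$. We show that they can come exponentially close to having one.

\begin{theorem}\label{flat}
Assume \eqref{assumption}. Let $V_0\in C^\infty_\Gamma$ be a trigonometric
polynomial and $K\in\na$. Then there exists $C>0$ such that, for every large
$N\in\na$, there are $V\in C^\infty_\Gamma$, $k_1\in\re^n$ and $E\in[1,N^C]$ with
$\|V-V_0\|_{C^K}\le1/N$ and
$$\dist\big(E,\spec H_V(k)\big)\le2^{-N}\quad\text{for all }|k-k_1|\le N^{-C}.$$
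\end{theorem}

The following upper bound shows that Theorem \ref{slow} is sharp. It holds in all
dimensions, and the case $s=0$ involves no loss of derivatives.

\begin{theorem}\label{upper}
For every $n\ge1$ there exists $c_n>0$ with the following property. Let $\Gamma$
be any lattice, $V\in C^\infty_\Gamma$, $2<p\le\infty$ and $s\ge0$. Then
$$\|u(t,\cdot)\|_{M^{p,p}}\le C\big(\log(2+|t|)\big)^{-c_n(s+1-2/p)}
\|u_0\|_{M^{p',p'}_s},\quad u_0\in\cS(\re^n)$$
for all $t\in\re$, where $u(t,x)$ is the solution of \eqref{SE}.
\end{theorem}

\begin{remark}
Assume \eqref{assumption} and let $w$ be positive and nonincreasing. Then
\emph{$\|u(t,\cdot)\|_{M^{\infty,\infty}}=O(w(t))$ as $t\to\infty$ for all
$V\in C^\infty_\Gamma$ and $u_0\in\cS(\re^n)$ if and only if
$w(t)\ge(\log t)^{-A}$ for some $A$ and all large $t$.}
One implication is Theorem \ref{upper}. The other is Theorem \ref{slow} applied
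to $T^{-1/2}+w(\sqrt T)$.

We prove no lower bound for $n=2$ or for the other lattices in $\re^3$, and we do
not determine the best power of the logarithm for a fixed $s$. The genericity in
Theorem \ref{slow} is in the sense of Baire only.
\end{remark}

Theorem \ref{flat} is proved by two perturbations. A low frequency perturbation
creates an isolated group of about $N^n$ almost equal eigenvalues of one Bloch
operator. A high frequency perturbation then acts on this group as an arbitrary
Hermitian matrix, which we choose so that one band is constant to order $N$.

Several tools are borrowed. These are Bourgain's clusters of lattice points
\cite{Bourgain} (see Berti-Maspero \cite{BM} for general lattices), the gauge
transform (see Parnovski-Sobolev \cite{PS}), Kendall's mean square method
\cite{Kendall}, Wegner's monotonicity argument \cite{Wegner} and Thomas's complex
quasimomentum \cite{Thomas}. The use of a stable finite dimensional model follows
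Colin de Verdi\`ere \cite{CdV}. Our model is a branched version of the chain which
gives the dispersion law $|k|^N$ of chirally stacked graphene \cite{MM}.

Section 2 fixes the notation and Section 3 contains four lemmas. In Section 4 we
deduce Theorem \ref{slow} from Theorem \ref{flat}, which is proved in Section 5.
Section 6 is devoted to Theorem \ref{upper}.

\section{Preliminaries}

\subsection{Notations}
We write $\bra x=(1+|x|^2)^{1/2}$, $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$ and
$\Gamma^*=\{\mu:\mu\cdot\Gamma\subset2\pi\ze\}$. Positive constants $C,c$ may
depend on $\Gamma$ and on the data fixed in the statement being proved. They never
depend on the large parameters $N,B,\lambda,t$. A quantity is
$O(\lambda^{-\infty})$ if it is $O(\lambda^{-A})$ for every $A$.

If $M_{22}$ is invertible, the \emph{Schur complement} of a block operator
$M=(M_{ij})_{i,j=1,2}$ is $M^\sharp=M_{11}-M_{12}M_{22}^{-1}M_{21}$. It satisfies
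\begin{align}\label{schur}
M(y,-M_{22}^{-1}M_{21}y)=(M^\sharp y,0).
\end{align}

\subsection{Wave Packet Transform and Modulation Spaces}
For $\varphi\in\cS(\re^n)\setminus\{0\}$ put
$\varphi_{x,\xi}(y)=e^{iy\cdot\xi}\varphi(y-x)$ and
$$W_\varphi f(x,\xi)=\bra{f,\varphi_{x,\xi}},\qquad
\|f\|_{M^{p,q}_s}=\big\|\|\bra\xi^sW_\varphi f(x,\xi)\|_{L^p_x}\big\|_{L^q_\xi}.$$
We omit $s$ when $s=0$. Different windows give equivalent norms, $M^{2,2}=L^2$,
and
\begin{align}\label{inversion}
f=(2\pi)^{-n}\|\varphi\|_{L^2}^{-2}\iint W_\varphi f(x,\xi)\,\varphi_{x,\xi}\,dx\,d\xi
\end{align}
(see \cite{Grochenig}). We fix $\varphi$ so that $\hat\varphi(0)\ne0$ and
$\hat\varphi$ is supported in a ball about $0$, of radius at most $1$, whose
$\Gamma^*$-translates are disjoint.

\subsection{Bloch Decomposition}
Let $H_V=-\frac12\Delta+V$ and $V=\sum_{\mu\in\Gamma^*}V_\mu e^{i\mu\cdot x}$.
We realize $H_V(k)$ on $\ell^2(\Gamma^*)$, with standard basis $(\delta_m)$, by
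$$(H_V(k)\psi)(m)=\tfrac12(m+k)\cdot(m+k)\,\psi(m)+\sum_\mu V_\mu\psi(m-\mu).$$
This also makes sense for $k\in\co^n$. For real $k$, the solution of \eqref{SE}
satisfies
$$(\hat u(t,k+m))_m=e^{-itH_V(k)}(\hat u_0(k+m))_m .$$
By Plancherel's theorem and the choice of $\varphi$,
\begin{align}\label{gabor}
\bra{e^{-itH_V}\varphi_{x,\xi},\varphi_{y,\eta}}
=\int e^{i(y-x)\cdot k}\bra{e^{-itH_V(k)}\delta_0,a(k)}\,dk .
\end{align}
Here $a$ is a smooth $\ell^2(\Gamma^*)$-valued function supported in
$|k-\xi|\le1$, and $\|a\|+\|\nabla a\|\le C$ uniformly in $x,\xi,y,\eta$.

\section{Key Lemmas}

The first lemma splits a Bloch operator into small blocks. Let $k_0\in\re^n$ and
$\lambda\ge B$, with $B$ large. Put
$$S=\{m\in\Gamma^*:\big||m+k_0|^2-\lambda^2\big|\le2B\},\qquad
X=\{m\in\Gamma^*:\dist(m,S)\le B\}.$$
Note that $\#X\le C\lambda^n$. A \emph{block} is a class of the equivalence
relation on $X$ generated by $|m-m'|\le B$. For an operator $H$ on
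$\ell^2(\Gamma^*)$ and $Y\subset\Gamma^*$, let $H^Y$ be its compression to
$\ell^2(Y)$.

\begin{lemma}\label{blocks}
$(i)$ Every block has diameter at most $D=B^{C_0}$, where $C_0$ depends only on $n$.

$(ii)$ Let $U\in C^\infty_\Gamma$ have frequencies in $|\mu|\le\rho$, where
$1\le\rho\le B$, and let $\|U\|_{L^\infty}\le C$. Let $|k-k_0|\le1/\lambda$,
$|E-\lambda^2/2|\le B/4$ and $H=H_U(k)$. Then $H^X=\bigoplus_{\cC}H^{\cC}$, the sum
being over the blocks. If $Y$ is $X$ or $\Gamma^*$, and a unit vector
$\psi\in\ell^2(Y)$ satisfies $\|(H^Y-E)\psi\|\le\varepsilon$, then
$$\|\psi-1_X\psi\|+\|(H-E)1_X\psi\|\le C(\varepsilon+2^{-B/\rho}).$$
\end{lemma}

This is essentially known. We need uniformity in $k_0$, so a proof is included in
the Appendix.

The next lemma is the finite dimensional model. Let $o_0,\dots,o_n$ be the vertices
of a regular simplex inscribed in the unit sphere of $\re^n$, and fix a small
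$c_*=c_*(n)>0$. For large $N$ put
$$\cA=\{\alpha\in\ze_{\ge0}^n:|\alpha|\le N\},\qquad
\cJ=\cA\times\{0,\dots,n\},\qquad r=\#\cJ ,$$
so that $N\le r\le N^{n+1}$.

\begin{lemma}\label{model}
Let $N$ be large and let $v_j\in\re^n$, $j\in\cJ$, satisfy
$|v_{\alpha,l}-o_l|\le c_*$. Let $\cE(\kappa,Z)$ be an $r\times r$ matrix depending
continuously on $\kappa$ in the closed unit polydisc of $\co^n$ and on a Hermitian
matrix $Z$ with $\|Z\|\le r^9$. Suppose that $\cE$ is holomorphic in $\kappa$, is
Hermitian for real $\kappa$, and satisfies $\|\cE\|\le r^{-8}$. Then there exists
such a $Z$ for which
$$M(\kappa)=\diag(v_j\cdot\kappa)+Z+\cE(\kappa,Z)$$
has an eigenvalue in $[-2^{-N},2^{-N}]$ for every $\kappa\in\re^n$ with
$|\kappa|\le1/2$.
\end{lemma}

\begin{proof}
First, we choose coordinates. Fix $\alpha$ and consider the corresponding copy of
$\co^{n+1}$. There are $t_0,\dots,t_n\ge c$ with $\sum t_i=1$ and
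$\sum t_iv_{\alpha,i}=0$. Let $u_0=(\sqrt{t_i})_i$, and let $\Lambda_l$ be the
diagonal matrix of the $l$-th components of the $v_{\alpha,i}$. The vectors
$\Lambda_1u_0,\dots,\Lambda_nu_0$ form a basis of $u_0^\perp$. Let $u_1,\dots,u_n$
be the dual basis of $u_0^\perp$, and write vectors as
$y_\alpha u_0+\sum_lz_{\alpha,l}u_l$. This real change of coordinates and its
inverse are bounded uniformly in $N$. For real $\kappa$, the Hermitian form of
$\diag(v_j\cdot\kappa)$ becomes
$$2\Rea\sum_{\alpha,l}\kappa_l\,y_\alpha\overline{z_{\alpha,l}}
+(\text{a bounded form in $z$, linear in }\kappa).$$
We work with the matrices of the forms in these coordinates, extended
holomorphically in $\kappa$.

For each $\beta\in\cA\setminus\{0\}$ choose $l(\beta)$ with $\beta_{l(\beta)}>0$.
Let $\beta^-$ be obtained from $\beta$ by lowering this entry by one. This makes
$\cA$ a tree with root $0$. Put $z_\beta=z_{\beta^-,l(\beta)}$, and let $z'$ denote
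the remaining $z$-coordinates. For $b\in[-r^{-6},r^{-6}]^{\cA}$ define $Z=Z(b)$ by
the form
\begin{align}\label{formZ}
-2\Rea\sum_{\beta\ne0}y_\beta\overline{z_\beta}+r^8|z'|^2
+\Rea\sum_{\alpha}b_\alpha y_\alpha\overline{y_0}.
\end{align}
Then $\|Z\|\le r^9$.

The Schur complement which eliminates $z'$ is $M_0(\kappa)+R$, where
$R=Z_b+O(r^{-8})$ and $Z_b$ is the matrix of the last term of \eqref{formZ}. In
particular $\|R\|\le2r^{-5}$. The matrix $M_0$ is symmetric, its $yy$-block
vanishes, and its $zy$-block is
$$y\longmapsto(\kappa_{l(\beta)}y_{\beta^-}-y_\beta)_{\beta\ne0}.$$
Hence the vector $Y$ with $y_\alpha=\kappa^\alpha$ and $z=0$ satisfies $M_0Y=0$,
$Y^{\mathsf T}M_0=0$ and $\|Y\|^2\le r$.

Deleting the row and the column of $y_0$ from $M_0$ leaves a matrix
$$\begin{pmatrix}0&F^{\mathsf T}\\F&F'\end{pmatrix},\qquad\|F'\|\le C.$$
Since $\cA$ is a tree, $F$ is invertible and each entry of $-F^{-1}$ is $0$ or a
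monomial in $\kappa$. So $\|F^{-1}\|\le r$, and the displayed matrix has an inverse
of norm at most $Cr^2$ on the whole unit polydisc.

Let $f(\kappa,b)$ be the scalar Schur complement of $M_0+R$ onto $y_0$. It does not
change when the basis vector of $y_0$ is replaced by $Y$. Therefore
$$f(\kappa,b)=Y^{\mathsf T}RY+O(r^2\|R\|^2\|Y\|^2)
=\sum_{\alpha\in\cA}b_\alpha\kappa^\alpha+g(\kappa,b),\qquad|g|\le Cr^{-7}.$$
The function $g$ is holomorphic in $\kappa$ and real for real $\kappa$. By Cauchy's
inequalities, its Taylor coefficients $g_\alpha(b)$ lie in $[-r^{-6},r^{-6}]$. They
are continuous in $b$, so Brouwer's theorem gives $b$ with $b_\alpha=-g_\alpha(b)$
for all $\alpha\in\cA$.

For this $b$, all Taylor coefficients of $f$ of order at most $N$ vanish, and
$|f|\le2r^{-5}$. The Schwarz lemma gives $|f|\le r^{-5}2^{-N}$ for $|\kappa|\le1/2$.
Using \eqref{schur} twice and returning to the original coordinates, we obtain
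$\psi\ne0$ with $\|M(\kappa)\psi\|\le2^{-N}\|\psi\|$.
\end{proof}

The third lemma supplies the plane waves on which the model will be realized.
Assumption \eqref{assumption} is needed here.

\begin{lemma}\label{points}
Assume \eqref{assumption} and let $\Sigma\subset\Gamma^*\setminus\{0\}$ be finite.
There exist $c_0\in(0,1)$ and $a_0\ge n+1$ with the following property. Let
$a_1,a_2>0$, let $a_3$ be large enough in terms of $a_1,a_2$, and put
$\rho=N^{a_0}$, $\sigma=N^{-a_1}$, $L=N^{a_2}$. For all large $N$ there are
$\lambda\in[N^{a_3},2N^{a_3}]$, $k_0\in\re^n$ and vectors
$$\xi_j=m_j+k_0\in\Gamma^*+k_0,\qquad\nu_j\in\Gamma^*,\quad0<|\nu_j|\le\rho
\qquad(j\in\cJ)$$
such that, with $\omega_j=\xi_j/|\xi_j|$ and $\theta_j=\nu_j/|\nu_j|$, the following
hold.
\begin{enumerate}
\item[$(i)$] $|\omega_{\alpha,l}-o_l|\le c_*/2$.
\item[$(ii)$] Each of the following numbers is at least $1/\rho$:
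\begin{gather*}
|\omega_i-\omega_j-\omega_{i'}+\omega_{j'}|\quad(i\ne j,\ (i,j)\ne(i',j')),
\qquad|\omega_j\cdot\mu|\quad(\mu\in\Sigma),\\
|\omega_j\cdot\theta_i|\quad(i\ne j),\qquad
|\det(\omega_j\cdot\theta_i)_{i,j\in J}|\quad(J\subset\cJ,\ 2\le\#J\le n).
\end{gather*}
\item[$(iii)$] $\big||\xi_j|^2-\lambda^2\big|\le2\sigma$ and
$|\xi_j\cdot\nu_j|\le|\nu_j|^2/8$.
\item[$(iv)$] $\big|\xi_j\cdot\mu+\frac12|\mu|^2\big|\ge4c_0$ for $\mu\in\Gamma^*$
with $0<|\mu|\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
First, we choose target directions. Take independent random orthonormal pairs
$(\omega_j^0,\theta_j^0)$, uniformly distributed subject to
$|\omega^0_{\alpha,l}-o_l|<c_*/4$. The manifold of orthonormal pairs is connected,
since $n\ge3$. The squares of the expressions in $(ii)$ are real analytic functions
of boundedly many pairs, and they are of finitely many types. None vanishes
identically. For the determinant, take the $\omega_j$ orthonormal and let the
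$\theta_j$ be a cyclic permutation of them.

By the sublevel set estimate for real analytic functions, each expression is smaller
than $\delta$ with probability $O(\delta^c)$. There are at most $N^C$ of them. So we
can fix the pairs so that all the expressions are at least $\delta$, where
$\delta=N^{-C}$. Then $(i)$ and $(ii)$ hold whenever $\rho\ge2/\delta$ and
$|\omega_j-\omega_j^0|+|\theta_j-\theta_j^0|\le C\delta^2$.

Next, let $n=3$. In suitable orthonormal coordinates,
$qb\ze^3\subset\Gamma^*\subset b\ze^3$ with $q\in\na$ and $b>0$. We use Duke's
theorem with a power saving (\cite{Duke}, \cite{DSP}; see \cite[Section 1.4]{BSR}):
if $R\not\equiv7\pmod8$ is square-free, every unit vector is within $CR^{-c}$ of
some $a/\sqrt R$ with $a\in\ze^3$ and $|a|^2=R$.

Thus there are $\zeta_j\in qb\ze^3$, of a common length at most $N^C$, whose
directions are within $\delta^2$ of $\omega_j^0$. The lattice
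$\zeta_j^\perp\cap qb\ze^3$ contains two independent vectors of length at most
$|\zeta_j|$. So it contains a vector $\nu_j$ of length at most $N^C$ whose direction
is within $C\delta^2$ of $\theta_j^0$. This determines $a_0$. Put $k_0=0$,
$\xi_j=\ell\zeta_j$ and $\lambda=|\xi_j|$ with a suitable $\ell\in\na$. Then $(iii)$
is clear. Also $(iv)$ holds, because $\xi_j\cdot\mu\in\ell qb^2\ze$ and $\ell$ is
much larger than $L^2$.

Finally, let $n\ge4$. A cap of radius $\delta^2$ contains more than $N^{n+1}$
directions of vectors in $\Gamma^*$ of length at most $N^C$, while only $O(N^n)$
vectors are shorter than $8N$. So we can choose $\nu_j$ primitive, with
$8N\le|\nu_j|\le N^C$ and $|\theta_j-\theta_j^0|\le\delta^2$. This determines $a_0$.
In the rest of the proof, exponents $C$ may depend on $a_1,a_2$ but not on $a_3$.

Fix $j$. If $\mu\in\Gamma^*\setminus\ze\nu_j$, the projection of $\mu$ onto
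$\theta_j^\perp$ has length at least $c/\rho$. Hence the unit vectors
$\omega\in\theta_j^\perp$ with $|\omega\cdot\mu|\le\varepsilon$ have measure
$O(\varepsilon\rho)$. It follows that the unit sphere of $\theta_j^\perp$ contains a
cap $O$ of radius $N^{-C}$, within $C\delta^2$ of $\omega_j^0$, such that
$$|\omega\cdot\mu|\ge N^{-C}\quad\text{for }\omega\in O,\
\mu\in\Gamma^*\setminus\ze\nu_j,\ |\mu|\le L.$$
Put $\tau=\sigma/(2\lambda)$ and $\lambda=N^{a_3}$. If $a_3$ is large, every vector
\begin{align}\label{region}
\xi_j=y\theta_j+\sqrt{\lambda^2-y^2}\,\omega+\zeta,\qquad
|y|\le N,\quad\omega\in O,\quad\zeta\in\theta_j^\perp,\ |\zeta|\le\tau
\end{align}
has direction within $C\delta^2$ of $\omega_j^0$ and satisfies $(iii)$ and $(iv)$.
For $\mu\in\ze\nu_j$, $(iv)$ follows from $(iii)$. It remains to find $k_0$ such that
$\Gamma^*+k_0$ meets all the sets \eqref{region}.

Let $y,\omega,\zeta$ be independent, with smooth bump densities $N^{-1}\beta(y/N)$,
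$\chi(\omega)$ and $\tau^{1-n}\phi(\zeta/\tau)$ supported in the indicated sets. Let
$F$ be the density of the vector \eqref{region}. Writing $x'$ for the projection of
$x$ onto $\theta_j^\perp$, we have
$$\hat F(x)=\hat\phi(\tau x')\int N^{-1}\beta(y/N)e^{-iy\,x\cdot\theta_j}\,
\widehat{\chi\,d\omega}\big(\sqrt{\lambda^2-y^2}\,x'\big)\,dy .$$
By stationary phase, $\widehat{\chi\,d\omega}(z)$ and its gradient are
$O(N^C|z|^{-(n-2)/2})$. Integrating by parts at most once in $y$, and using
$N|x'|/\lambda\le N^C\tau|x'|$, we get
$$|\hat F(x)|\le N^C(\lambda|x'|)^{-(n-2)/2}\bra{x\cdot\theta_j}^{-1}\bra{\tau x'}^{-1}.$$
Let $2c_1$ be the length of a shortest nonzero vector of $\Gamma$. Then
$$\sum_{x\in\Gamma,\ |x'|\ge c_1}|\hat F(x)|^2\le N^C\lambda^{2-n}\tau^{-1}
\le N^C\lambda^{3-n}.$$
If $x\in\Gamma\setminus\{0\}$ and $|x'|<c_1$, then $|x\cdot\theta_j|\ge|x|/2$. For
$l\ge1$, the $l$-th derivative of $\sqrt{\lambda^2-y^2}$ is $O(N^{-l})$ on $|y|\le N$
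when $\lambda\ge N^2$. So repeated integration by parts gives
$|\hat F(x)|\le C_l(N|x|)^{-l}$ for these $x$. Since $n\ge4$, we conclude for large
$a_3$ that
$$\sum_{x\in\Gamma\setminus\{0\}}|\hat F(x)|^2\le N^{-n-2}.$$

Now apply Parseval's identity and Chebyshev's inequality to $\sum_{m}F(m+k)$. The
proportion of $k\in\re^n/\Gamma^*$ for which $\Gamma^*+k$ misses the set
\eqref{region} is at most $N^{-n-2}$. As $r\le N^{n+1}$, some $k_0$ works for all $j$.
\end{proof}

The last lemma, a quantitative form of Thomas's argument, is used for Theorem
\ref{upper}. Fix $e_0\in(2\pi)^{-1}\Gamma\setminus\{0\}$, so that
$e_0\cdot\Gamma^*\subset\ze$.

\begin{lemma}\label{thomas}
Let $V\in C^\infty_\Gamma$, $k_0\in\re^n$, $\lambda\ge1$, and let $v,b\in\re$ satisfy
$|v|\le C\lambda$, $|b|\le C\lambda^2$. If $0<\varepsilon<1$ and
$$\dist\big(vz+b,\spec H_V(k_0+ze_0)\big)\le\varepsilon$$
for all $z$ in an interval $I\subset[-1,1]$, then $|I|\le C\varepsilon^{c/\lambda^n}$.
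\end{lemma}

\begin{proof}
Write $A(z)=H_V(k_0+ze_0)-vz-b=A_0(z)+V$. The entries of the diagonal operator
$A_0(z)$ have imaginary parts
$$(\Ima z)\big(e_0\cdot(m+k_0)-v+|e_0|^2\Rea z\big).$$
Choose $z_*$ with $|z_*|\le C$ so that $\Ima z_*=4\|V\|_{L^\infty}+1$ and the second
factor lies in $\frac12+\ze$. Then $A(z_*)^{-1}$ is $A_0(z_*)^{-1}$ times an operator
of norm at most $2$.

Put $R(z)=(A(z)-A(z_*))A(z_*)^{-1}$. For $z$ in a fixed disc, the entries of the
diagonal operator $(A(z)-A(z_*))A_0(z_*)^{-1}$ are $O(1)$, and they are
$O(|m+k_0|^{-1})$ for $|m+k_0|\ge C\lambda$. So the Schatten norm satisfies
$\|R(z)\|_{n+1}^{n+1}\le C\lambda^n$.

We use the following bounds for regularized determinants
(\cite[Theorem 9.2]{Simon}), with $l=n+1$:
\begin{gather*}
|{\det}_l(1+R)|\le e^{C\|R\|_l^l},\\
|{\det}_l(1+R)-{\det}_l(1+R')|\le\|R-R'\|_l\,e^{C(1+\|R\|_l+\|R'\|_l)^l}.
\end{gather*}
The entire function $f(z)=\det_{l}(1+R(z))$ satisfies $f(z_*)=1$, and
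$|f|\le e^{C\lambda^n}$ on any fixed disc. For $z\in I$, the operator
$1+R(z)=A(z)A(z_*)^{-1}$ becomes singular after a rank one perturbation of norm
$O(\varepsilon)$. So $|f|\le\varepsilon e^{C\lambda^n}$ on $I$. On the other hand,
Cartan's minimum modulus estimate (\cite[Chapter I, Theorem 11]{Levin}) gives
$\sup_I|f|\ge(|I|/C)^{C\lambda^n}$. The lemma follows.
\end{proof}

\section{Proof of Theorem \ref{slow}}

In this section we take Theorem \ref{flat} for granted. Define continuous seminorms
on $\cS(\re^n)$ by
$$q_{V,T}(u_0)=\frac1T\int_0^T\sup_\eta|\bra{e^{-itH_V}u_0,\varphi_{0,\eta}}|\,dt
\le\frac1T\int_0^T\|u(t,\cdot)\|_{M^{\infty,\infty}}dt .$$

Fix a trigonometric polynomial $V_0$ and $K\in\na$. For large $T$, let $V,k_1,E$ be
given by Theorem \ref{flat} with $N=\lceil\log_2T\rceil$. Let $\Pi(k)$ be the spectral
projection of $H_V(k)$ for $I=[E-1/T,E+1/T]$. For $|k-k_1|\le N^{-C}$ its range
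contains an eigenvector. Since $E\le N^C$, at least half of the mass of this
eigenvector lies in $|m+k_1|\le N^{C}$. Hence there is $m$ with $|m+k_1|\le N^C$ and
$$\int_{|k-k_1|\le N^{-C}}\|\Pi(k)\delta_m\|^2dk\ge N^{-C'}.$$
Put $\xi=m+k_1$. For $k$ near $k_1$, the fiber of $\varphi_{0,\xi}$ is
$\hat\varphi(k-k_1)\delta_m$. So the spectral measure $\mu$ of $\varphi_{0,\xi}$
satisfies $\mu(I)\ge cN^{-C'}$. By the positivity of the Fej\'er kernel,
$$\frac1T\int_{-T}^T\Big(1-\frac{|t|}T\Big)e^{itE}
\bra{e^{-itH_V}\varphi_{0,\xi},\varphi_{0,\xi}}\,dt\ge c\,\mu(I).$$
The modulus of the integrand is even in $t$. We have thus found $V$ and $\xi$ with
\begin{align}\label{lower}
\|V-V_0\|_{C^K}\le\frac1{\log T},\quad\bra\xi\le(\log T)^C,\quad
q_{V,T}(\varphi_{0,\xi})\ge(\log T)^{-C}.
\end{align}

For $l\in\na$, let $\mathcal G_l$ be the set of $V\in C^\infty_\Gamma$ for which there
exist $T\ge l+1$ and $\xi\in\re^n$ with
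$$q_{V,T}(\varphi_{0,\xi})>l\bra\xi^lw(T).$$
This set is open, because $\|e^{-itH_V}-e^{-itH_{V'}}\|\le|t|\,\|V-V'\|_{L^\infty}$.
It is dense by \eqref{lower} and the assumption on $w$, since $V_0$ and $K$ are
arbitrary.

Let $V\in\bigcap_l\mathcal G_l$, with corresponding $T_l$ and $\xi_l$. Any continuous
seminorm of $\varphi_{0,\xi}$ grows at most polynomially in $\xi$. So the seminorms
$q_{V,T_l}/w(T_l)$ are not equicontinuous on $\cS(\re^n)$. By the Banach-Steinhaus
theorem, $\sup_lq_{V,T_l}(u_0)/w(T_l)=\infty$ for a residual set of $u_0$.
\hfill$\square$

\section{Proof of Theorem \ref{flat}}

A constant in $V_0$ only shifts the spectrum, so we assume that $V_0$ has mean zero.
Let $\Sigma$ be the set of its frequencies. We apply Lemma \ref{points}, choosing the
parameters in the order
$$\rho=N^{a_0}\ge r,\quad\sigma=\rho^{-2K-8},\quad B=N\rho,\quad D=B^{C_0},\quad
L=D\sigma^{-3},$$
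and finally $a_3$ so large that $\lambda\ge L^{3}$. All these parameters lie between
$N^{-C}$ and $N^C$. We use the blocks associated with $k_0,\lambda,B$. Let $\cC_j$ be
the block containing $m_j\in S$. These blocks are distinct by Lemma \ref{points}
$(ii)$. Put
$$d_k(m)=\tfrac12(|m+k|^2-\lambda^2),\qquad
\gamma_j=\sum_\pm\big(\tfrac12|\nu_j|^2\pm\xi_j\cdot\nu_j\big)^{-1}.$$
By Lemma \ref{points} $(iii)$, $4\le\gamma_j|\nu_j|^2\le5$. We consider the potentials
$$U_g=V_0+\sum_{j\in\cJ}2g_j\cos(\nu_j\cdot x),\qquad
g\in\mathcal Q=\{g:g_j>0,\ \sigma\le\gamma_jg_j^2\le8\sigma\}$$
and the parameter set
$$\Omega=\{(k,E):|k-k_0|\le\sigma/(2\lambda),\ -5\sigma\le E-\lambda^2/2\le-4\sigma\}.$$
Since $g_j\le2\rho\sqrt\sigma$, we have $\|U_g-V_0\|_{C^K}\le C\rho^{-2}\le1/(2N)$.
In Steps 1 and 2, $H$ stands for $H_{U_g}(k)$.

We record one estimate. Let $\psi$ be a unit eigenvector of a block $H^{\cC}$ with
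eigenvalue within $1$ of $\lambda^2/2$. Then $\|d_k\psi\|\le C$. If
$|d_k(m+\nu)-d_k(m)|\ge R$ for all $m\in\cC$, it follows that
\begin{align}\label{response}
|\bra{e^{i\nu\cdot x}\psi,\psi}|
\le\sum_m\frac{|d_k(m)|+|d_k(m+\nu)|}{R}\,|\psi(m)\psi(m+\nu)|\le\frac CR .
\end{align}

\medskip\noindent
{\bf Step 1. We make $r$ eigenvalues of $H^X$ coincide.}
Let $\cC$ be a block contained in $\{|m-m_j|\le L\}$. Write
$$H^{\cC}-\lambda^2/2=d_k+U'+U'',$$
where $U'$ is the compression of $2g_j\cos(\nu_j\cdot x)$. By Lemma \ref{points}
$(ii)$, $|d_k(m)-d_k(m')|\ge c\lambda/\rho$ whenever $U''(m,m')\ne0$. Put
$$\Theta(m,m')=\frac{U''(m,m')}{d_k(m')-d_k(m)}$$
for these pairs, and $\Theta(m,m')=0$ otherwise. Then $\Theta$ is skew-adjoint,
$\|\Theta\|\le C\rho/\lambda$ and $[d_k,\Theta]=-U''$. Hence
$$e^{-\Theta}(H^{\cC}-\lambda^2/2)e^{\Theta}=d_k+U'+O(\rho/\lambda).$$
By Lemma \ref{points} $(iii)$ and $(iv)$, $|d_k(m_j)|\le2\sigma$, and
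$|d_k(m)|\ge3c_0$ for $m\in\cC\setminus\{m_j\}$. So if $\cC\ne\cC_j$, then $H^{\cC}$
has no eigenvalue within $c_0$ of $\lambda^2/2$. If $\cC=\cC_j$, it has exactly one,
$E_j(k,g)$, which is simple and real analytic. Perturbation theory gives
\begin{align}
E_j&=\lambda^2/2+d_k(m_j)-\gamma_jg_j^2+O(g_j^3+\rho/\lambda),\label{Ej}\\
\psi_j&=\delta_{m_j}-g_j\sum_\pm
\frac{\delta_{m_j\pm\nu_j}}{\frac12|\nu_j|^2\pm\xi_j\cdot\nu_j}
+O(g_j^2+\rho/\lambda),\label{psij}
\end{align}
where $\psi_j$ is a unit eigenvector. We have
$\partial_{g_i}E_j=\bra{2\cos(\nu_i\cdot x)\psi_j,\psi_j}$ and
$\nabla_kE_j=\sum_m(m+k)|\psi_j(m)|^2$. From \eqref{psij}, \eqref{response} and Lemma
\ref{blocks} $(i)$,
\begin{align}\label{jacobian}
\partial_{g_j}E_j\le-\gamma_jg_j\le-\sigma,\quad
|\partial_{g_i}E_j|\le\frac{C\rho}\lambda\ \ (i\ne j),\quad
\nabla_kE_j=\xi_j+O(D).
\end{align}

Let $(k,E)\in\Omega$. The error in \eqref{Ej} is $o(\sigma)$. So $E_j>E$ on the face
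$\gamma_jg_j^2=\sigma$ of the box $\mathcal Q$, and $E_j<E$ on the opposite face. By the
Poincar\'e-Miranda theorem there is an interior point $g=g(k,E)$ of $\mathcal Q$ with
$$E_j(k,g)=E\quad\text{for all }j\in\cJ .$$
By \eqref{jacobian}, the matrix $(\partial_{g_i}E_j)$ and its averages along segments
are diagonally dominant, with inverses of norm at most $2/\sigma$. Hence $g(k,E)$ is
unique and real analytic.

Let $\dot g$ be the derivative of $g(k,E)$ in a direction $(e,h)\in\re^n\times\re$ with
$|e|=1$ and $|h|\le2\lambda$. Then $\sum_i(\partial_{g_i}E_j)\dot g_i=h-e\cdot\nabla_kE_j$.
From \eqref{jacobian} we obtain, in turn,
\begin{align}\label{gdot}
\max_i|\dot g_i|\le C\lambda/\sigma,\qquad
|\dot g_j|\le CD\rho^2\sigma^{-2}\quad\text{if }h=e\cdot\xi_j .
\end{align}

\medskip\noindent
{\bf Step 2. We move all other eigenvalues away.}
From now on $g=g(k,E)$. Let $\cC$ be a block not treated in Step 1. Take
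$m\in\cC\cap S$ and put $\xi=m+k_0$, $\omega=\xi/|\xi|$. Then $|\xi-\xi_j|\ge L/2$ for
all $j$. Let
$$J=\{j\in\cJ:|\omega\cdot\theta_j|\le\rho^{-2}\}.$$
We claim that $\#J<n$ and that there is a direction $(e,h)$ as above with
\begin{align}\label{direction}
e\cdot\xi_j=h\quad(j\in J),\qquad e\cdot\xi-h\ge L/2 .
\end{align}

If $J\subset\{j\}$ for some $j$, take $e=(\xi-\xi_j)/|\xi-\xi_j|$ and $h=e\cdot\xi_j$.
Otherwise, let $J'\subset J$ with $2\le\#J'\le n$. Suppose that
$|\omega-\sum_{j\in J'}t_j\omega_j|\le\rho^{-2}$. Taking scalar products with $\theta_i$,
$i\in J'$, and using the determinant bound in Lemma \ref{points} $(ii)$, we get
$|t_j|\le C/\rho$. This contradicts $|\omega|=1$. So $\omega$ has distance more than
$\rho^{-2}$ from the span of $\{\omega_j\}_{j\in J'}$. These vectors are independent, so
$\#J'=n$ is impossible. Thus $\#J<n$, and we may take $J'=J$, $h=0$ and a unit vector $e$
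orthogonal to the span with $e\cdot\omega\ge\rho^{-2}$. This proves the claim.

Let $E'(k,E)$ be one of the ordered eigenvalues of $H^{\cC}$. Along each line with
direction $(e,h)$, the function $E'-E$ is continuous and piecewise analytic. Its
derivative is
$$e\cdot\xi-h+O(D)+\sum_j\dot g_j\bra{2\cos(\nu_j\cdot x)\psi,\psi}$$
for some unit eigenvector $\psi$. Suppose $|E'-E|\le1/2$. By \eqref{gdot}, the terms with
$j\in J$ contribute $O(D\rho^2\sigma^{-2})$. For $j\notin J$, \eqref{response} applies with
$R=c\lambda\rho^{-2}$, so these terms contribute $O(r\rho^2/\sigma)$. Both amounts are
$o(L)$. By \eqref{direction}, the derivative is at least $1$ wherever $|E'-E|\le1/2$.

Since $\Omega$ is convex and $|(e,h)|\le3\lambda$, the subset of $\Omega$ on which
$|E'-E|\le\lambda^{-4n}$ has measure $O(\lambda^{1-4n})$. There are $O(\lambda^n)$ block
eigenvalues in all, and
$$|\Omega|\ge c\sigma^{n+1}\lambda^{-n}\ge\lambda^{-2n-1}.$$
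As $n\ge3$, these subsets do not cover $\Omega$. Together with Step 1, this gives
$(k_1,E)\in\Omega$ such that $H^X$ has the eigenvalue $E$ with eigenvectors $\psi_j$,
$j\in\cJ$, and all its remaining eigenvalues have distance at least $\lambda^{-4n}$ from $E$.

We fix this point and put
$$V_1=U_{g(k_1,E)},\qquad A=H_{V_1}(k_1)-E.$$
Let $\Psi:\co^{\cJ}\to\ell^2(\Gamma^*)$ be the isometry with columns $\psi_j$, and let
$Q=1-\Psi\Psi^*$. Then
\begin{align}\label{isolated}
\|A\Psi\|\le Cr2^{-N},\qquad\|(QAQ)^{-1}\|\le C\lambda^{4n}\ \text{ on the range of }Q.
\end{align}
The first bound is Lemma \ref{blocks} $(ii)$ with $Y=X$, since $B/\rho=N$. For the second,
let $\psi=Q\psi$ be a unit vector with $\|QA\psi\|\le c\lambda^{-4n}$. Then
$\|A\psi\|\le2c\lambda^{-4n}$. If $c$ is small, Lemma \ref{blocks} $(ii)$ with $Y=\Gamma^*$
gives
$$\|1_X\psi\|\ge\tfrac12,\qquad\|(H^X-E)1_X\psi\|<\tfrac12\lambda^{-4n}.$$
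This is impossible, because $1_X\psi$ is orthogonal to all $\psi_j$.

\medskip\noindent
{\bf Step 3. We realize an arbitrary Hermitian matrix.}
For $i\ne j$ put $t_{ij}=\bra{e^{i(m_i-m_j)\cdot x}\psi_j,\psi_i}$. Then
$t_{ji}=\overline{t_{ij}}$, and $|t_{ij}|\ge1/2$ by \eqref{psij}. For a Hermitian matrix $Z$
define the real trigonometric polynomial
$$V_Z=\sum_{i\ne j}\frac{Z_{ij}}{t_{ij}}e^{i(m_i-m_j)\cdot x}+\sum_i2s_i\cos(\nu_i\cdot x),$$
where $(s_i)$ solves $\sum_i(\partial_{g_i}E_j)s_i=Z_{jj}$ for all $j$.

The vector $\psi_j$ is supported within $D$ of $m_j$. So, by the first condition in Lemma
\ref{points} $(ii)$, the mode $m_i-m_j$ contributes only to the entry $(i,j)$ of
$\Psi^*V_Z\Psi$. The cosines contribute only to the diagonal, because distinct blocks are more
than $\rho$ apart. Hence
\begin{align}\label{realize}
\Psi^*V_Z\Psi=Z,\qquad\|V_Z\|_{C^K}\le N^C\|Z\|.
\end{align}
Let $P$ be multiplication by the vector $m+k_1$. The supports of the $\psi_j$ are disjoint, so
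$$\lambda^{-1}\Psi^*(\kappa\cdot P)\Psi=\diag(v_j\cdot\kappa),\qquad
v_j=\omega_j+O(D/\lambda).$$
These $v_j$ satisfy the assumption of Lemma \ref{model}.

\medskip\noindent
{\bf Step 4. We flatten a band.}
Let $\kappa$ be in the unit polydisc, $\|Z\|\le r^9$ and $0<\varepsilon<1$. We have
$$H_{V_1+\varepsilon V_Z}(k_1+\varepsilon\kappa/\lambda)-E=A+\varepsilon R,\qquad
R=\frac{\kappa\cdot P}\lambda+V_Z+\frac{\varepsilon\,\kappa\cdot\kappa}{2\lambda^2}.$$
From \eqref{isolated}, \eqref{realize} and
$\|P\psi\|^2\le2\bra{A\psi,\psi}+C\lambda^2\|\psi\|^2$, we get
$$\|R\Psi\|+\|\Psi^*R\|+\|R(QAQ)^{-1}\|\le N^C,$$
with $C$ independent of $\varepsilon$. If $\varepsilon N^C\le1/2$, then $Q(A+\varepsilon R)Q$
is invertible on the range of $Q$. The Schur complement of $A+\varepsilon R$ onto the range of
$\Psi$ is then
$$\varepsilon\big(\diag(v_j\cdot\kappa)+Z+\cE(\kappa,Z)\big),\qquad
\|\cE\|\le N^{C}(\varepsilon+\varepsilon^{-1}2^{-N}).$$
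Here $\cE$ is continuous, holomorphic in $\kappa$, and Hermitian for real $\kappa$.

Take $\varepsilon=N^{-a}$ with $a$ fixed and so large that, for large $N$, we have
$\|\cE\|\le r^{-8}$ and $\|\varepsilon V_Z\|_{C^K}\le1/(2N)$. Let $Z$ be given by Lemma
\ref{model} and put $V=V_1+\varepsilon V_Z$. Then $\|V-V_0\|_{C^K}\le1/N$. By \eqref{schur},
for every real $k$ with $|k-k_1|\le\varepsilon/(2\lambda)$ there is $\psi\ne0$ such that
$$\|(H_V(k)-E)\psi\|\le2^{-N}\|\psi\|.$$
Since $H_V(k)$ is self-adjoint, the theorem follows.
\hfill$\square$

\section{Proof of Theorem \ref{upper}}

Let $G$ denote the quantity \eqref{gabor}. It is bounded, and complex conjugation reverses
time, so we may assume that $t$ is positive and large. We shall prove, uniformly in $x,y,\eta$,
that
\begin{align}
|G|&\le C(t^{-1/2}+\bra\xi^{-\gamma}),\qquad\gamma=1/(2C_0+2),\label{high}\\
|G|&\le C_A(\log t)^{-A}\quad\text{for every $A$, if }\bra\xi\le(\log t)^{1/(n+2)}.\label{low}
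\end{align}
These estimates give $|G|\le C\bra\xi^s(\log t)^{-(s+\gamma)/(n+2)}$ for all $\xi$. By
\eqref{inversion}, the case $p=\infty$ follows with $c_n=\gamma/(n+2)$. Complex interpolation
with the conservation of the $L^2$ norm gives the other cases.

\medskip
First, we prove \eqref{high}. We may assume that $\lambda=|\xi|$ is large. Put $e=\xi/\lambda$,
$B=\lambda^\gamma$ and $D=B^{C_0}$, so that $D^2/\lambda=B^{-2}$. Let
$\chi\in C_0^\infty((-\frac18,\frac18))$ satisfy $0\le\chi\le1$ and $\chi=1$ near $0$. For
$|k-\xi|\le2$ define
$$A(k)=H_V(k)-\tfrac12|k|^2=\tfrac12|m|^2+k\cdot m+V,\qquad
\psi_\tau(k)=e^{-i\tau A(k)}\chi(A(k)/B)\delta_0 .$$
Since $\|A\delta_0\|\le C$, we have $\|\psi_0-\delta_0\|\le C/B$ and $\|A\psi_\tau\|\le C$.

Write $\partial_e=e\cdot\nabla_k$, so that $\partial_eA=e\cdot m$. The commutator
$[e\cdot m,A]$ is bounded. So Duhamel's formula gives
$\|\partial_ee^{-i\tau A}\delta_0\|\le C\tau^2$, and the Fourier representation of $\chi$ gives
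$\|\partial_e\psi_0\|\le C$. Also
$$\lambda\,e\cdot m=A-V-\tfrac12|m|^2-(k-\xi)\cdot m .$$
Using Duhamel's formula again, we get
\begin{align}\label{derivative}
\|\partial_e\psi_t(k)\|\le C+Ct\lambda^{-1}h(k),\qquad
h(k)=\sup_\tau\|\bra m^2\psi_\tau(k)\|.
\end{align}

We claim that
\begin{align}\label{localization}
\int_{|k-\xi|\le1}h(k)\,dk\le CD^2 .
\end{align}
It is enough to bound the mean of $h$ on a ball $|k-k_0|\le1/(2\lambda)$ with $|k_0-\xi|\le1$.
Apply Lemma \ref{blocks} with $|k_0|$ in place of $\lambda$ and $\rho=\sqrt B$. Let $U$ be the
part of $V$ with frequencies $|\mu|\le\rho$, so that $\|V-U\|_{L^\infty}=O(\lambda^{-\infty})$,
and let $H=H_U(k)$.

Let $\cC_*$ be the block containing $0$. If a block $\cC$ contains a point $m$ with $|m|>4D$,
then the difference between an ordered eigenvalue of $H^{\cC}$ and one of $H^{\cC_*}$ increases
at a rate at least $1$ in the direction $m/|m|$. There are $O(\lambda^{2n})$ such differences.
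So, outside a subset of the ball of relative measure $O(\lambda^{-2})$, all of them exceed
$\lambda^{-2n-3}$ in modulus. On the exceptional subset we use the bound $h\le C\lambda^2$.

Let $k$ be outside this subset. The vector $\psi_\tau$ is a combination of $O(\lambda^n)$ unit
eigenvectors $\phi$ of $H_V(k)$, with coefficients bounded by $|\phi(0)|$. The eigenvalue of
$\phi$ has distance at least $\frac12\lambda^{-2n-3}$ either from $\spec H^{\cC_*}$, or from the
spectra of all the above blocks $\cC$. By Lemma \ref{blocks} $(ii)$, either $\phi(0)$ or
$1_{|m|>4D}\,\phi$ is $O(\lambda^{-\infty})$. Hence
$\|1_{|m|>4D}\,\psi_\tau\|=O(\lambda^{-\infty})$ uniformly in $\tau$. By elliptic regularity
$\|\bra m^4\psi_\tau\|\le C\lambda^4$, and the Schwarz inequality gives $h(k)\le CD^2$. This
proves \eqref{localization}.

By \eqref{gabor},
$$G=\int e^{i(y-x)\cdot k-it|k|^2/2}\bra{\psi_t(k),a(k)}\,dk+O(B^{-1}).$$
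We cut off smoothly the slab $|e\cdot(k-(y-x)/t)|\le\delta$ and integrate by parts in the
direction $e$ outside it. From \eqref{derivative} and \eqref{localization},
$$|G|\le C\big(B^{-1}+\delta+\delta^{-1}(t^{-1}+B^{-2})\big).$$
Taking $\delta=t^{-1/2}+B^{-1}$, we obtain \eqref{high}.

\medskip
Next, we prove \eqref{low}. Now put $\lambda=(\log t)^{1/(n+1)}$. By Fubini's theorem, it is
enough to show that the integral of the integrand of \eqref{gabor} over a segment
$$k=k_0+ze_0,\qquad|z|\le\tfrac12\lambda^{-2n},\qquad|k_0-\xi|\le2,$$
is $O(\lambda^{-\infty})$.

The operator $H_V(k_0)$ has $O(\lambda^n)$ eigenvalues below $3\lambda^2$. Choose
$E_*\in[\lambda^2,2\lambda^2]$ at distance at least $c\lambda^{2-n}$ from its spectrum. Let
$\Pi(z)$ be the Riesz projection of $H_V(k_0+ze_0)$ for the circle of radius $E_*$ about $0$.
By the resolvent expansion, it is holomorphic for $|z|\le\lambda^{-2n}$, and
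$\|\Pi(z)-\Pi(0)\|\le C\lambda^{2n-1}|z|$. On the range of $\Pi(0)$ put
$$\Phi(z)=\Pi(z)\big(\Pi(0)\Pi(z)\Pi(0)\big)^{-1/2},\qquad
M(z)=\Phi(\bar z)^*H_V(k_0+ze_0)\Phi(z).$$
For real $z$, $\Phi(z)$ is an isometry onto the range of $\Pi(z)$, and
$$\|(1-\Pi(z))\delta_0\|\le\lambda^{-2l}\|H_V(k)^l\delta_0\|\le C_l(\bra\xi/\lambda)^{2l}$$
for every $l\in\na$. This is $O(\lambda^{-\infty})$.

The matrix $M(z)$ is holomorphic, and its size and norm are at most $\lambda^C$. Its Taylor
polynomial $M_1(z)$ of degree $\lceil3\log_2t\rceil\le\lambda^C$ differs from it by at most
$t^{-2}$ on the segment. With $v=e_0\cdot(y-x)/t$, it remains to estimate
\begin{align}\label{finite}
\int e^{itvz}\bra{e^{-itM_1(z)}f_1(z),f_2(z)}\,dz,
\end{align}
where $f_1=\Phi^*\delta_0$ and $f_2=\Phi^*a$ have $C^1$ norms at most $\lambda^C$.

By Rellich's theorem, $M_1(z)=\sum_jE_j(z)\Pi_j(z)$ for real $z$, with distinct real analytic
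functions $E_j$ and real analytic orthogonal projections $\Pi_j$. The minimal polynomial
$q(z,E)=\prod_j(E-E_j(z))$ is a polynomial in $(z,E)$ which divides $\det(E-M_1(z))$. We have
$$E_j'=-\frac{\partial_zq}{\partial_Eq}(z,E_j),\qquad
\Pi_j=\frac{\tilde q(z,E_j,M_1)}{\partial_Eq(z,E_j)},\qquad
\tilde q(z,E,F)=\frac{q(z,E)-q(z,F)}{E-F}.$$
So $E_j'$, $E_j''$ and the real and imaginary parts of the entries of $\Pi_j$ are rational
functions of $(z,E_j(z))$ of degree at most $\lambda^C$. By B\'ezout's theorem, each of them is
constant or takes every value at most $\lambda^C$ times. Thus the entries of $\Pi_j$ have total
variation at most $\lambda^C$. Moreover, the segment splits into at most $\lambda^C$ intervals
$I$ on which $E_j'$ is monotone and either $|E_j'-v|\ge t^{-1/2}$ or $|E_j'-v|\le t^{-1/2}$.

By van der Corput's lemma, an interval of the first kind contributes $O(\lambda^Ct^{-1/2})$ to
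the $j$-th term of \eqref{finite}. On an interval $I$ of the second kind, there is $b\in\re$ such
that $vz+b$ is within $t^{-1/2}$ of an eigenvalue of $H_V(k_0+ze_0)$ below $E_*$. Suppose
$|I|\ge t^{-1/4}$. The $O(\lambda^n)$ ordered eigenvalues below $E_*$ are $C\lambda$-Lipschitz in
$z$, and one of them is $t^{-1/2}$-close to $vz+b$ at two points at least $c|I|\lambda^{-n}$
apart. Hence $|v|\le C\lambda$ and $|b|\le C\lambda^2$. Lemma \ref{thomas} now gives
$$|I|\le Ct^{-c/\lambda^n}=Ce^{-c\lambda}.$$
Therefore \eqref{finite} is $O(\lambda^C(t^{-1/4}+e^{-c\lambda}))$, which proves \eqref{low}.
\hfill$\square$

\appendix
\section{}

\noindent{\bf Proof of Lemma \ref{blocks}.}
$(i)$ Let $\cC$ be a block and $\Xi=(\cC\cap S)+k_0$. Every point of $\cC$ is within $B$ of
$\cC\cap S$, and $\Xi$ is connected by steps of length at most $3B$. Put $R_0=3B$ and
$R_{l+1}=R_l^{n+2}$. It is enough to show that $\Xi$ has diameter at most $R_{n+1}$.

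For $\xi\in\Xi$, let $F_l(\xi)$ be the span of the vectors $\xi'-\xi$ with $\xi'\in\Xi$ and
$|\xi'-\xi|\le R_l$. Each such vector $\mu$ lies in $\Gamma^*$ and satisfies
$|\xi\cdot\mu|\le R_l^2$. Independent vectors of $\Gamma^*$ span a parallelepiped of volume at
least $c$. So, by Cramer's rule, the projection of $\xi$ onto $F_l(\xi)$ has length at most
$CR_l^{n+1}$.

Suppose that the diameter exceeds $R_{n+1}$. Put $n_l=\min_\xi\dim F_l(\xi)$. Let $0\le l\le n$
and choose $\xi$ with $\dim F_{l+1}(\xi)=n_{l+1}$. By connectedness, there is $\xi'\in\Xi$ with
$$R_{l+1}/4\le|\xi'-\xi|\le R_{l+1}/2.$$
The space $F_{l+1}(\xi)$ contains $F_l(\xi)$, $F_l(\xi')$ and $\xi'-\xi$. If $n_l=n_{l+1}$, the
three spaces coincide, and then $|\xi'-\xi|\le CR_l^{n+1}$. This is false for large $B$. Hence
$n_0<n_1<\dots<n_{n+1}\le n$, which is impossible.

$(ii)$ Distinct blocks are more than $\rho$ apart, so $H^X$ is their direct sum. For $m\notin S$
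we have $\big|\frac12|m+k|^2-E\big|\ge B/2$. Let $b_l$ be the norm of the restriction of $\psi$ to
$\{\dist(m,S)>l\rho\}$. Restricting $(H^Y-E)\psi$ to $\{\dist(m,S)>(l+1)\rho\}$, we get
$$\tfrac12B\,b_{l+1}\le\varepsilon+\|U\|_{L^\infty}b_l .$$
For large $B$ this gives $b_l\le2^{-l}+\varepsilon$. So the norm of $\psi$ on
$\{\dist(m,S)>B-\rho\}$ is at most $C(\varepsilon+2^{-B/\rho})$. Both $\psi-1_X\psi$ and
$[U,1_X]\psi$ depend only on this part of $\psi$. Since
$$(H-E)1_X\psi=1_X(H^Y-E)\psi+[U,1_X]\psi,$$
the lemma follows.
\hfill$\square$

\end{document}
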